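\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Super-roughness and Bragg glass fluctuations for the ground state of the discrete Gaussian surface in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the surface of minimal Dirichlet energy over a box of side $2L$ in $\Z^d$, when the height at each site must be an integer plus an independent uniform shift. The variance of the height has been predicted to be of order $(\log L)^2$ for $d=2$, $\log L$ for $d=3$, $\log\log L$ for $d=4$, and $1$ for $d\ge5$. We prove all four predictions. For $d=2$ we find the leading constant $1/(16\pi^2)$, and we show that the surface divided by $\sqrt{\log L}$ converges to a multiple of the Gaussian Free Field. The proofs rest on a change of variables in the environment, after which the height is a linear statistic of a decorated uniform spanning tree. This gives an exact formula for the annealed covariance on every finite graph.
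\end{abstract}

\section{Introduction}

\subsection{Overview}

The discrete Gaussian surface on a disordered substrate is a basic example of an elastic medium in a random potential that is periodic in the height. Models in this class describe crystal surfaces, charge density waves and arrays of flux lines.

In two dimensions the surface is predicted to be \emph{super-rough} at low and at zero temperature, with variance of order $(\log L)^2$ instead of $\log L$ \cite{CO,TD}. For the ground state this is supported by simulations \cite{ZMS,RB} and by renormalization arguments \cite{LS}. In three dimensions the predicted order is $\log L$, which is the signature of the \emph{Bragg glass} \cite{Na,Ko,GL}. In four dimensions it is $\log\log L$ \cite{CGL}, and in higher dimensions the surface should be flat.

The closest rigorous result that we know is due to Garban and Sep\'ulveda \cite{GS}. They prove a logarithmic lower bound for $d=2$ at high temperature, for arbitrary shifts, and discuss the super-roughness conjecture. Surfaces in non-periodic random potentials are treated in \cite{DHP,DEHP}. For dimer models in random environment, annealed fluctuations larger than those of the Gaussian Free Field were found in \cite{BPZ,Zo}, where the disorder is constant along lines. To our knowledge, the predicted orders in dimensions two, three and four had not been proved for any model in the periodic class. We prove them for the ground state. Positive temperatures are not covered here.

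Our strategy has a parallel in the work of Zografos \cite{Zo} on the Aztec diamond. There, the moments of the height are first expressed exactly through linear statistics of the environment, by differentiating the Cauchy identity in the weights. Averaging comes last, and the height inherits its annealed fluctuations from these statistics, whether or not the weights are independent.

Our model has no Schur functions, but it admits a reduction of the same kind if we give up independence. We encode the independent shifts by a spanning tree with labels on its edges, and the height becomes exactly a linear statistic of this new environment. The matrix-tree identity then takes the place of the Cauchy identity. In two dimensions, we obtain both the covariance and the Central Limit Theorem by varying its weights.

Several ingredients are classical. The Voronoi cell of the lattice of integral cuts was described in \cite{BHN}. The tiling of zonotopes by parallelepipeds goes back to Shephard \cite{Sh}, and we use it in the form given in \cite{BBY}. A related tiling was used in \cite{dJS} to compute the total second moment of the Voronoi cell of the lattice of flows. We also use Hill's formula for cycle fluxes \cite{Hi}, and an argument of Lyons, Peres and Schramm on intersections with loop-erased walk \cite{LPS}. We include proofs of the versions that we need.

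\subsection{The model}

Let $(V,E)$ be a finite connected graph with a root $o$. Multiple edges are allowed, but loops are not. Fix an orientation of each edge and write
\[ \nabla_e f=f(e^+)-f(e^-),\qquad \En(f,g)=\sum_{e\in E}\nabla_ef\,\nabla_eg,\qquad \En(f)=\En(f,f). \]
The environment is a family $(a_x)_{x\ne o}$ of independent uniform variables on $[0,1)$. The \emph{ground state} $h$ is the almost surely unique minimizer of $\En(h)$ subject to
\[ h(o)=0,\qquad h(x)\in a_x+\Z\quad\text{for } x\neq o. \]
All expectations involving $h$ are annealed, that is, taken over the environment. By symmetry, $\E h=0$.

Our main example is the \emph{wired box}. It is obtained from $\Z^d$ by merging all vertices outside $\Lambda=\{x:|x|_\infty<L\}$ into $o$ and deleting loops. This corresponds to zero boundary conditions.

\subsection{Main results}

We summarize the results here and refer to the later sections for the full statements. Constants $c,C>0$ depend only on $d$ unless stated otherwise, $\asymp$ means equality up to such factors, and $L$ is large.

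\begin{theorem}[Super-roughness; Theorems \ref{var2} and \ref{clt}]
For the wired box in $d=2$,
\[ \Var h(0)=\frac{(\log L)^2}{16\pi^2}+O(\log L). \]
Moreover, $\sqrt{4\pi/\log L}\;h$ converges, against smooth test functions, to the Gaussian Free Field with zero boundary values.
\end{theorem}

\begin{theorem}[Higher dimensions; Theorem \ref{high}]
For the wired box,
\[ \Var h(0)\asymp\begin{cases}\log L,& d=3,\\ \log\log L,& d=4,\\ 1,& d\ge5.\end{cases} \]
\end{theorem}

Both theorems follow from an identity that holds on every graph.

\begin{theorem}[Informal version of Theorem \ref{cov}]
The variance of $\En(f,h)$ is a Dirichlet form in $f$. Apart from a nearest-neighbor term, its conductance between two vertices is a weighted count of the triples of disjoint paths joining them.
\end{theorem}

Section \ref{prelim} contains the change of variables and the facts on random walk that we need. Section \ref{seccov} proves the covariance formula. Section \ref{sec2d} treats $d=2$, and Section \ref{sechigh} treats $d\ge3$.

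\section{Preliminaries}\label{prelim}

\subsection{Ground states and spanning trees}

Let $\dv$ be the adjoint of $\nabla$ and let $\Delta=\dv\nabla$. For a nonempty set $A\subset V$, let $\tau(A)$ be the determinant of $\Delta$ with the rows and columns in $A$ removed. By the matrix-tree theorem, it counts the spanning trees of the graph with $A$ contracted. For a subgraph we apply this notation to its vertex set, and we put $\tau=\tau(\{o\})$.

Functions on edges are regarded as antisymmetric under reversal. A \emph{cycle} is a simple cycle with distinct edges. Call $w\in\R^E$ \emph{generic} if its sum $w(K)$ along every oriented cycle $K$ is nonzero. For a spanning tree $T$ and $e\notin T$, let $K(T,e)$ be the cycle in $T\cup\{e\}$, oriented like $e$.

\begin{proposition}\label{tree}
Fix a generic $w$. Let $T$ be a uniform spanning tree. Given $T$, let $J_e$, $e\in T$, be independent and uniform on $[-\frac12,\frac12]$, and let
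\begin{equation}\label{sign}
J_e=\tfrac12\sgn w(K(T,e))\qquad\text{for } e\notin T.
\end{equation}
Then $h$ and $J$ can be coupled so that
\begin{equation}\label{linear}
\En(f,h)=\sum_{e\in E}J_e\nabla_ef\qquad\text{for all } f:V\to\R.
\end{equation}
\end{proposition}

\begin{proof}
We work in $\R^{V\setminus\{o\}}$, where $\det\Delta=\tau$. The Voronoi cell
\[ P=\{g:\En(g)\le\En(g+n)\text{ for all } n\in\Z^{V\setminus\{o\}}\} \]
is a fundamental domain of the integer lattice, up to a null set. Hence it has volume $1$, and $h$ is uniform on $P$.

Let $Z=\{\dv J:\|J\|_\infty\le\frac12\}$. If $\Delta g=\dv J$ with $\|J\|_\infty\le\frac12$, then for integer $n$,
\[ \En(g+n)-\En(g)=\sum_e\big((\nabla_en)^2+2J_e\nabla_en\big)\ge\sum_e\big((\nabla_en)^2-|\nabla_en|\big)\ge0. \]
Thus $\Delta^{-1}Z\subset P$.

For a spanning tree $T$, let $Z_T\subset Z$ be the image of those $J$ that satisfy \eqref{sign}. The reduced incidence matrix of a tree has determinant $\pm1$, so $Z_T$ is a parallelepiped of volume $1$. We claim that these sets tile $Z$.

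Take $q\in Z$ such that $\sum_{x\in S}q(x)\notin\frac12\Z$ for all nonempty $S\subset V\setminus\{o\}$. This excludes a null set. Consider the polytope of all $J$ with $\|J\|_\infty\le\frac12$ and $\dv J=q$. For each such $J$, the edges with $|J_e|<\frac12$ connect $V$, by the choice of $q$. At an extreme point they contain no cycle, so they form a spanning tree $T$. For any other point $J'$ of the polytope,
\[ \la w,J'-J\ra=\sum_{e\notin T}(J'_e-J_e)\,w(K(T,e)). \]
If \eqref{sign} holds, then $J$ is therefore the unique maximizer of $\la w,\cdot\ra$. If \eqref{sign} fails at $e$, a small flow around $K(T,e)$ increases $\la w,J\ra$. Hence $q$ lies in exactly one $Z_T$, as claimed.

It follows that $\Delta^{-1}Z$ has volume $1$, so it equals $P$ up to a null set. For the random $J$ of the statement, $\dv J$ is uniform on $Z$. We may therefore take $h=\Delta^{-1}\dv J$.
\end{proof}

\begin{remark}
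Since $P$ is convex, $h(x)$ has a log-concave density. If $s^2$ is its variance, the standard bounds for such densities give $\PP(|h(x)|\le ts)\le Ct$ and $\PP(|h(x)|\ge ts)\le Ce^{-ct}$. Our variance estimates thus describe the typical size of the height.
\end{remark}

\subsection{Spanning trees and erased cycles}

The \emph{weight} of a walk $(x_0,\dots,x_n)$, with its edges specified, is $\prod_{0<i<n}(\deg x_i)^{-1}$. Let $\NN$ be the resulting measure on \emph{excursions}, that is, on walks from $o$ to $o$ with no other visit to $o$. After its first step, an excursion is a simple random walk stopped at $o$.

We write $\LE$ for chronological loop erasure. Whenever the walk steps on its current loop-erased path, a terminal part of that path is erased together with this step. What is erased is either an oriented cycle or a single edge traversed twice. At the end of an excursion everything has been erased.

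For an unoriented cycle $K$, put $m(K)=\tau(K)/\tau$. For distinct $v,v'\in K$, let $H_K(v,v')$ be the total weight of the walks from $v$ to $v'$ that use no edge of $K$ and have no intermediate vertex in $K$. The self-avoiding ones are the \emph{chords} of $K$.

\begin{lemma}\label{erased}
For every cycle $K$,
\[ H_K(v,v')=\sum_{\text{chords }\gamma\text{ from } v\text{ to } v'}\frac{\tau(K\cup\gamma)}{\tau(K)}. \]
Moreover, for each of the two orientations of $K$, the $\NN$-integral of the number of times it is erased equals $m(K)$.
\end{lemma}

\begin{proof}
Let $\gamma=(x_0,\dots,x_k)$ be a self-avoiding path that meets a set $A$ exactly at $x_0$, and let $e$ be an edge at $x_k$. Consider the walks with no intermediate vertex in $A$, whose last step is $e$, and whose loop erasure before that step is $\gamma$. Put $A_j=A\cup\{x_1,\dots,x_j\}$. Decomposing at the last visits to $x_1,\dots,x_k$ and using Cramer's rule, we find that their total weight is
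\[ \prod_{j=1}^k\big(\Delta|_{V\setminus A_{j-1}}\big)^{-1}(x_j,x_j)=\prod_{j=1}^k\frac{\tau(A_j)}{\tau(A_{j-1})}=\frac{\tau(A\cup\gamma)}{\tau(A)}. \]
Taking $A=K$ gives the first claim.

Now take $A=\{o\}$. The step $e$ erases the oriented cycle $K$ exactly when $\gamma$ followed by $e$ consists of a path $\pi$ from $o$ to its first vertex in $K$, and then one turn around $K$. A spanning tree of the graph with $K$ contracted contains exactly one such $\pi$. Hence $\sum_\pi\tau(\pi\cup K)=\tau(K)$.
\end{proof}

\subsection{Random walk in the box}

Put $\la v\ra=1+|v|$, $\delta(v)=L-|v|_\infty$ and $B(z,r)=\{x:|x-z|_\infty\le r\}$. Let $G=(\Delta|_\Lambda)^{-1}$ and $g=G(0,\cdot)$, with $g(o)=0$. Then $h(0)=\En(g,h)$.

We use the following standard estimates. They follow from the expansions of the Green function and the potential kernel, and the difference estimates for harmonic functions \cite[Chapters 4 and 6]{LL}, after reflection in the faces of the box. For an edge $e$ at $v\in\Lambda$,
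\begin{equation}\label{grad}
|\nabla_eg|\le C\la v\ra^{1-d}.
\end{equation}
For $d\ge3$ there is $c_d>0$ such that
\begin{equation}\label{green}
0\le g(v)\le C\la v\ra^{2-d},\qquad g(v)=c_d|v|^{2-d}+O(|v|^{-d}+L^{2-d})\quad(v\ne0).
\end{equation}
For $d=2$ and $0<2|y|\le|v|\le L/2$,
\begin{equation}\label{green2}
g(v+y)-g(v)=-\frac{v\cdot y}{2\pi|v|^2}+O\Big(\frac{|y|^2}{|v|^2}+\frac{|y|}L\Big).
\end{equation}
For $d=2$, if $e,e'$ are edges at $v,v'\in\Lambda$ in the directions $i,j$, and $y=v-v'\neq0$, then
\begin{equation}\label{mixed}
|\nabla_e\nabla_{e'}G|\le\frac C{|y|^2},\qquad
\nabla_e\nabla_{e'}G=\frac1{2\pi}\partial_i\partial_j\log|y|+O\big(|y|^{-3}+\delta(v)^{-2}\big).
\end{equation}

For $d\ge3$ and a finite $A\subset\Z^d$, let $\Cp(A)$ be the infimum of the energies of finitely supported functions equal to $1$ on $A$. Equivalently, it is $2d$ times the sum over $x\in A$ of the probability that the walk from $x$ never returns to $A$. Capacity is monotone and subadditive. For $r\ge2$, put
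\[ \kappa(r)=r\quad(d=3),\qquad \kappa(r)=r^2/\log r\quad(d=4),\qquad \kappa(r)=r^2\quad(d\ge5). \]

\begin{lemma}\label{cap}
Let $d\ge3$, and let $X$ be simple random walk on $\Z^d$ with any starting point. For integers $r\ge2$,
\[ \E\big[\Cp(X[0,\infty)\cap B(z,r))^2\big]\le C\kappa(r)^2. \]
\end{lemma}

\begin{proof}
We first bound $\E[\Cp(X[0,r^2])^2]$ by $C\kappa(r)^2$. For $d=3$ use $\Cp(A)\le C(1+\operatorname{diam}A)$, and for $d\ge5$ use $\Cp(A)\le2d|A|$. For $d=4$ it is known that $\E\Cp(X[0,n])\le Cn/\log n$ for $n\ge2$ \cite{ASS}. Cut the walk into $r$ pieces of length $r$. Their capacities are independent and at most $Cr$, so the second moment of their sum is at most $(Cr^2/\log r)^2+Cr^3$.

Now cover the visits to $B(z,r)$ by time windows of length $r^2$, each starting at the first visit after the previous window. With probability at least $c$, the walk ends a window outside $B(z,2r)$ and never returns to $B(z,r)$. So the $k$th window exists with probability at most $(1-c)^{k-1}$. The strong Markov property and Minkowski's inequality finish the proof.
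\end{proof}

\section{The Annealed covariance on a general graph}\label{seccov}

A \emph{theta graph} with poles $v\ne v'$ is a union of three distinct self-avoiding paths from $v$ to $v'$ with disjoint interiors. Define
\[ \theta(v,v')=\frac1\tau\sum_{\Theta\text{ with poles } v,v'}\tau(\Theta),\qquad
\En_K(f)=\min\{\En(u):u=f\text{ on } K\}. \]
In this minimum the root is an ordinary vertex, so $u(o)$ is free if $o\notin K$.

\begin{theorem}\label{cov}
For every finite connected graph and every $f:V\to\R$,
\begin{align}
\Var\En(f,h)&=\sum_e\Big(\frac1{12}+\frac{\PP(e\notin T)}6\Big)(\nabla_ef)^2+\frac12\sum_{\{v,v'\}}\theta(v,v')\big(f(v)-f(v')\big)^2\label{theta}\\
&=\frac1{12}\En(f)+\frac16\sum_Km(K)\,\En_K(f).\label{cycles}
\end{align}
The sums run over unordered pairs of vertices and unoriented cycles. Moreover,
\begin{equation}\label{chords}
3\theta(v,v')=\sum_{K\ni v,v'}m(K)H_K(v,v').
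\end{equation}
\end{theorem}

\begin{proof}
Square \eqref{linear} and take expectations. Since $\E J_e^2=\frac1{12}\PP(e\in T)+\frac14\PP(e\notin T)$, the diagonal terms give the first sum in \eqref{theta}. Off-diagonal terms involving a tree edge have mean zero. What remains is
\[ \frac1\tau\sum_T\ \sum_{\substack{e,e'\notin T\\ e\ne e'}}J_eJ_{e'}\nabla_ef\,\nabla_{e'}f. \]
We group its terms according to the subgraph $W=T\cup\{e,e'\}$. This is a connected spanning subgraph with a two-dimensional cycle space. Either it has exactly two cycles, which are edge-disjoint, or its cycles form a theta graph.

In the first case $e$ and $e'$ range independently over the two cycles. By \eqref{sign}, $J_e=\frac12$ in the direction in which its cycle has positive $w$-sum. The sum of $\nabla f$ around a cycle vanishes, so $W$ contributes zero.

In the second case, orient the three paths $P_1,P_2,P_3$ from $v$ to $v'$. Let $w_1,w_2,w_3$ be their $w$-sums, which are distinct. The edges $e,e'$ range over $P_i$ and $P_j$ with $i\ne j$. If $k$ is the third index, then $J_e=\frac12\sgn(w_i-w_k)$ and $J_{e'}=\frac12\sgn(w_j-w_k)$. The sum of $\nabla f$ along each path is $f(v')-f(v)$. Hence $W$ contributes
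\[ \frac14\big(f(v')-f(v)\big)^2\sum_{(i,j,k)}\sgn(w_i-w_k)\sgn(w_j-w_k)=\frac12\big(f(v')-f(v)\big)^2. \]
Indeed, among the six permutations, the product of signs is $-1$ for the two in which $w_k$ is the middle value, and $+1$ for the other four. A given theta graph $\Theta$ arises from exactly $\tau(\Theta)$ subgraphs $W$. This proves \eqref{theta}.

A theta graph is a cycle with a chord in exactly three ways, so \eqref{chords} follows from Lemma \ref{erased}. Eliminating the vertices outside $K$, that is, taking the Schur complement of $\Delta$, gives
\[ \En_K(f)=\sum_{e\in K}(\nabla_ef)^2+\sum_{\{v,v'\}\subset K}H_K(v,v')\big(f(v)-f(v')\big)^2. \]
Finally, $\PP(e\notin T)=\sum_{K\ni e}m(K)$, by summing over the possible cycles $K(T,e)$. These three identities turn \eqref{theta} into \eqref{cycles}.
\end{proof}

\begin{example}
Join $o$ to a single vertex $x$ by $k$ edges, and let $f=\mathbf 1_x$. Then $h(x)$ is uniform on $[-\frac12,\frac12]$ and $\En(f,h)=kh(x)$. Here $\theta(o,x)=\binom k3/k$, and \eqref{theta} reads
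\[ \frac{k^2}{12}=\frac k{12}+\frac{k-1}6+\frac{(k-1)(k-2)}{12}. \]
\end{example}

\section{The Annealed Central Limit Theorem in two dimensions}\label{sec2d}

In this section the graph is the wired box in $\Z^2$. Its dual is the $2L\times2L$ grid. Choose any face $u_0$ as the outer face, and choose $w$ with counterclockwise sum $1$ around every other face. This is possible because these faces form a basis of the cycle space. Every counterclockwise cycle then has positive $w$-sum.

The edges outside $T$ are dual to a uniform spanning tree of the dual graph, which we orient towards $u_0$. The dual of $e\notin T$ points from the inside of $K(T,e)$ to the outside. Given $f$, define an antisymmetric function on dual edges by $\alpha(u,u')=\nabla_ef$, where $e$ is oriented to have $u$ on its left and $u'$ on its right. Then \eqref{linear} becomes
\begin{equation}\label{planar}
\En(f,h)=\sum_{e\in T}J_e\nabla_ef+\frac12Y,\qquad Y=\sum_{u\ne u_0}\alpha(u,\operatorname{parent}(u)).
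\end{equation}

We now give the directed dual edges the weights $e^{t\alpha}$. The directed matrix-tree theorem gives
\begin{equation}\label{mgf}
\E e^{tY}=\frac{\det D_t}{\det D_0},\qquad (D_t\phi)(u)=\sum_{u'\sim u}e^{t\alpha(u,u')}\big(\phi(u)-\phi(u')\big),
\end{equation}
where $u\neq u_0$ and $D_t$ acts on functions vanishing at $u_0$.

Write $D_t=D_0+tA+\frac{t^2}2A'+O(t^3)$. The sum of $\alpha(u,\cdot)$ is the circulation of $\nabla f$ around $u$, which is zero. So $A$ is antisymmetric, and
\begin{equation}\label{forms}
\la\phi,A\psi\ra=\pm\sum_{v\in V}f(v)\,\Omega_v(\phi,\psi),\qquad
\la\phi,A'\psi\ra=\sum_e(\nabla_ef)^2\,\nabla_{e^*}\phi\,\nabla_{e^*}\psi.
\end{equation}
Here $\Omega_v(\phi,\psi)=\sum_i(\phi_i\psi_{i+1}-\phi_{i+1}\psi_i)$, where $i$ runs counterclockwise over the faces around $v$. The global sign plays no role. We put $S=D_0^{-1/2}AD_0^{-1/2}$.

\subsection{Computation of the covariance}

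\begin{lemma}\label{theta2}
For distinct $v,v'\in\Lambda$ and $y=v-v'$,
\[ \theta(v,v')\le\frac C{|y|^4},\qquad
\theta(v,v')=\frac1{\pi^2|y|^4}+O\Big(\frac1{|y|^5}+\frac1{|y|^2\delta(v)^2}\Big),\qquad
\theta(v,o)\le\frac C{\delta(v)^2}. \]
\end{lemma}

\begin{proof}
Differentiating the logarithm of \eqref{mgf} at $t=0$, we get $\E Y=\tr S=0$ and
\begin{equation}\label{varY}
\Var Y=\tr(D_0^{-1}A')-\tr S^2=\sum_e\PP(e\notin T)(\nabla_ef)^2+\|S\|_{\rm HS}^2.
\end{equation}
The second equality uses Kirchhoff's formula for the probability that $e^*$ belongs to the dual tree.

Let $\xi,\xi'$ be independent centered Gaussian vectors with covariance $D_0^{-1}$. Then $\|S\|_{\rm HS}^2=\E\la\xi,A\xi'\ra^2$. The two terms of \eqref{planar} are uncorrelated. Comparing their total variance with \eqref{theta}, we find
\[ \E\Big(\sum_vf(v)\Omega_v(\xi,\xi')\Big)^2=2\sum_{\{v,v'\}}\theta(v,v')\big(f(v)-f(v')\big)^2 \]
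for all $f$. Thus $\theta(v,v')=-\frac12\E[\Omega_v(\xi,\xi')\Omega_{v'}(\xi,\xi')]$.

A vertex $v\in\Lambda$ is surrounded by four faces. With the diagonal differences $d_1^v\phi=\phi_1-\phi_3$ and $d_2^v\phi=\phi_2-\phi_4$, we have
\begin{equation}\label{shoe}
\Omega_v(\phi,\psi)=d_1^v\phi\,d_2^v\psi-d_2^v\phi\,d_1^v\psi.
\end{equation}
Put $\chi_i(u)=\E[(d_i^v\xi)\,\xi(u)]$. By bilinearity,
\[ \theta(v,v')=-\Omega_{v'}(\chi_1,\chi_2)\qquad\text{for all } v'\in V\setminus\{v\}. \]

The covariance of $\nabla\xi$ is the orthogonal projection on dual gradients. These form the orthogonal complement of the primal gradients, so
\[ \E[\nabla_{e^*}\xi\,\nabla_{e'^*}\xi]=\mathbf 1_{e=e'}-\nabla_e\nabla_{e'}G. \]
For $v'\in\Lambda$, the quantity $\Omega_{v'}(\chi_1,\chi_2)$ is the determinant of the matrix $\E[d_i^v\xi\,d_j^{v'}\xi]$. Its entries are $O(|y|^{-2})$ by \eqref{mixed}, which gives the first bound. The Hessian of $\frac1{2\pi}\log|y|$ has determinant $-1/(4\pi^2|y|^4)$. Passing from coordinate differences to diagonal differences multiplies it by $2$ at each of $v$ and $v'$. Together with \eqref{mixed}, this gives the asymptotic formula.

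Finally, $\Omega_o$ does not change when constants are added to its arguments. So $|\Omega_o(\chi_1,\chi_2)|$ is at most $C$ times the product of the total variations of $\chi_1$ and $\chi_2$ along the boundary. By \eqref{mixed}, each of these is at most $C/\delta(v)$.
\end{proof}

\begin{theorem}\label{var2}
For the wired box in $d=2$, we have $\Var h(0)=(\log L)^2/(16\pi^2)+O(\log L)$.
\end{theorem}

\begin{proof}
Apply \eqref{theta} with $f=g$. The first sum is at most $\En(g)=g(0)=O(\log L)$. By \eqref{grad},
\[ |g(v)-g(v')|\le C\Big(1+\Big|\log\frac{\la v\ra}{\la v'\ra}\Big|\Big),\qquad
g(v)\le C\,\frac{\delta(v)}L\log\frac{4L}{\la v\ra}. \]
By Lemma \ref{theta2}, the pairs containing $o$ therefore contribute $O(1)$. It remains to estimate the sum over ordered pairs
\[ \frac14\sum_{v\ne v'\in\Lambda}\theta(v,v')\big(g(v)-g(v')\big)^2. \]

If $|v-v'|>|v|/2$, then $|v-v'|\ge\frac13\max(|v|,|v'|)$. These pairs contribute at most
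\[ C\sum_{v'\in\Lambda}\la v'\ra^{-4}\sum_{|v|\le|v'|}\Big(1+\log\frac{\la v'\ra}{\la v\ra}\Big)^2\le C\sum_{v'\in\Lambda}\la v'\ra^{-2}=O(\log L). \]
If $|v-v'|\le|v|/2$ and $|v|>L/2$, the summand is at most $CL^{-2}|v-v'|^{-2}$. These pairs also contribute $O(\log L)$.

For $2\le|v|\le L/2$ we use \eqref{green2}, Lemma \ref{theta2}, and
\begin{equation}\label{logsum}
\sum_{0<|y|\le R}\frac{(b\cdot y)^2}{|y|^4}=|b|^2\big(\pi\log R+O(1)\big),\qquad b\in\R^2.
\end{equation}
They give
\[ \frac14\sum_{0<|y|\le|v|/2}\theta(v,v+y)\big(g(v+y)-g(v)\big)^2=\frac{\log|v|}{16\pi^3|v|^2}+O\Big(\frac1{|v|^2}+\frac{\log L}{L|v|}\Big). \]
The errors sum to $O(\log L)$, while $\sum_{2\le|v|\le L/2}|v|^{-2}\log|v|=\pi(\log L)^2+O(\log L)$.
\end{proof}

\subsection{Asymptotic normality}

\begin{theorem}\label{clt}
Let $F\in C^2([-1,1]^2)$ vanish on the boundary. Put $f(x)=F(x/L)$ on $\Lambda$ and $f(o)=0$. Then $\sqrt{4\pi/\log L}\;\En(f,h)$ converges in law to a centered Gaussian variable of variance $\int|\nabla F|^2$. The convergence holds jointly for finitely many $F$.
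\end{theorem}

\begin{proof}
Constants may now depend on $F$. We first compute the variance from \eqref{theta}. The first sum and the pairs containing $o$ contribute $O(1)$. Fix a small $\varepsilon>0$. By Lemma \ref{theta2}, ordered pairs with $\delta(v)<\varepsilon L$ contribute $O(\varepsilon\log L)$, and those with $|v-v'|>\varepsilon L/2$ contribute $O_\varepsilon(1)$. To the other pairs we apply Taylor's formula and \eqref{logsum}. Letting $L\to\infty$ and then $\varepsilon\to0$, we get
\[ \frac{\Var\En(f,h)}{\log L}\longrightarrow\frac1{4\pi}\int|\nabla F|^2. \]
The first term of \eqref{planar} has bounded variance and can be discarded. By \eqref{varY}, $\|S\|_{\rm HS}^2/\log L\to\frac1\pi\int|\nabla F|^2$. Since $f(o)=0$, \eqref{forms} and \eqref{shoe} show that the operator norm of $S$ is at most $C\|F\|_\infty$.

Fix $s\in\R$ and let $t=s/\sqrt{\log L}$. Write $D_0^{-1/2}D_tD_0^{-1/2}=1+tS+R$. The remainder $R$ comes from the last two terms in
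\[ e^{t\alpha}=1+t\alpha+(\cosh t\alpha-1)+(\sinh t\alpha-t\alpha). \]
On each dual edge, the $\cosh$ term multiplies the product of two gradients. The $\sinh$ term multiplies the product of a gradient and the sum of the values at the two endpoints. As linear forms, with respect to the energy $\la\phi,D_0\phi\ra$, a gradient has norm at most $1$ and a value has norm at most $C\sqrt L$. Since $|\alpha|\le C/L$, the trace norm of $R$ is at most
\[ CL^2\big(t^2L^{-2}+|t|^3L^{-3}\sqrt L\big)\longrightarrow0. \]

As $S$ is real and antisymmetric, $\|(1+tS)^{-1}\|\le1$. Denoting its singular values by $s_j$, we obtain from \eqref{mgf}
\[ \log\E e^{tY}=\log\det(1+tS)+o(1)=\frac12\sum_j\log(1+t^2s_j^2)+o(1)\longrightarrow\frac{s^2}{2\pi}\int|\nabla F|^2. \]
Hence $Y/\sqrt{\log L}$ is asymptotically Gaussian with variance $\frac1\pi\int|\nabla F|^2$, and the claim follows from \eqref{planar}. Joint convergence follows by linearity in $F$.
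\end{proof}

\begin{remark}
The two theorems fit together as follows. At scale $\ell$ the surface looks like a Gaussian Free Field whose variance is multiplied by $(\log\ell)/(4\pi)$. Integrating this factor against $d\ell/(2\pi\ell)$ up to $L$ gives $(\log L)^2/(16\pi^2)$.
\end{remark}

\section{The Annealed fluctuations in higher dimensions}\label{sechigh}

For $d\ge3$ we have no determinantal formula for $\theta$. We estimate it through the cycles erased from an excursion.

\begin{theorem}\label{high}
For the wired box in $d\ge3$,
\[ \Var h(0)\asymp\sum_{\substack{r=2,4,8,\dots\\ r\le L}}\frac{\kappa(r)}{r^{d-2}}. \]
This is of order $\log L$ for $d=3$, $\log\log L$ for $d=4$, and $1$ for $d\ge5$.
\end{theorem}

\subsection{Two technical lemmas}

The first lemma will give the upper bound.

\begin{lemma}\label{upper}
Let $d\ge3$, let $r\ge2$ be an integer, and suppose that $B(z,5r)\subset\Lambda$. Then
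\[ \sum_{v\in B(z,r)}\ \sum_{v'\in V\setminus B(z,5r)}\theta(v,v')\le Cr^{d-2}\kappa(r). \]
\end{lemma}

\begin{proof}
Write $B=B(z,r)$. Call a cycle \emph{long} if it meets both $B$ and $V\setminus B(z,5r)$. Only long cycles contribute through \eqref{chords}.

For such a cycle $K$, the sum of $H_K(v,v')$ over our pairs is at most the total weight of the walks that go from $K\cap B$ to their first vertex outside $B(z,5r)$ without returning to $K\cap B$. From there, a walk on $\Z^d$ avoids $B$ forever with probability at least $c$. So this weight is at most $C\Cp(K\cap B)$. By Lemma \ref{erased}, the sum in the statement is at most
\begin{equation}\label{exc}
C\int N(X)\,\Cp(X\cap B)\,\NN(dX),
\end{equation}
where $N(X)$ is the number of long cycles erased from $X$.

Let $N'(X)$ be the total number of crossings by $X$ of the four layers $\{jr\le|x-z|_\infty\le(j+1)r\}$, $1\le j\le4$. We claim that $N\le2N'$.

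To each erased long cycle attach the time interval from its first step to its erasure. The walk is at the same vertex at both ends of this interval, and all steps in the interval have been erased by its end. Hence these intervals are nested or have disjoint interiors, and the steps of a cycle lie outside the intervals nested in its own. Under inclusion the intervals form a forest. In a forest, at least half of the nodes have at most one child.

For such a node, remove the interval of its child, if there is one. This leaves at most two time intervals, whose images share a vertex and together cover a long cycle. Let $\psi(x)$ be $|x-z|_\infty$ truncated to $[r,5r]$, with $\psi(o)=5r$. On one of these intervals, $\psi(X)$ varies by at least $2r$, so $X$ crosses one of the layers there. The intervals obtained from different nodes have disjoint interiors. This proves the claim.

The $\NN$-measure of the excursions that hit $B(z,4r)$ is the effective conductance between this cube and $o$, which is at most $Cr^{d-2}$. After the hitting time, $X$ is a stopped simple random walk. From the outer side of a layer, it never reaches the inner side with probability at least $c$. So $N'$ has a bounded conditional second moment. By Cauchy--Schwarz and Lemma \ref{cap}, \eqref{exc} is at most $Cr^{d-2}\kappa(r)$.
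\end{proof}

The second lemma will give the lower bound. It says that a walk crossing a box has a good chance to leave behind a loop-erased piece of large capacity, whatever its past. The exchange of the two futures in its proof is the idea of \cite{LPS}. For a large integer $r$, consider the following subsets of $\Z^d$:
\begin{gather*}
Q=(-r,8r)\times(-r,r)^{d-1},\qquad Q_{\rm end}=\{8r\}\times(-r,r)^{d-1},\\
Q_+=Q\cap\{x_1>0\},\qquad Q_-=Q\cap\{x_1<4r\}.
\end{gather*}

\begin{lemma}\label{thick}
Let $d\in\{3,4\}$. Let $\eta$ be any walk that ends at $0$ and avoids $Q_+\cup Q_{\rm end}$. Continue it by a simple random walk $X$, up to the exit time $\sigma$ from $Q$. Let $\pi$ be the longest initial segment of $\LE(\eta\oplus X[0,\sigma])$ with vertices in $\eta\cup Q_-$, and put $U=\pi\cap Q_+$. Then
\[ \PP\big(X_\sigma\in Q_{\rm end},\ \Cp(U)\ge c\kappa(r)\big)\ge c, \]
uniformly in $\eta$ and $r$.
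\end{lemma}

\begin{proof}
Let $Q'=[2r,3r]\times[-r/2,r/2]^{d-1}$. Let $X'$ be an independent simple random walk started from a uniform point of $Q'$. Let $M$ count the pairs $(k,n)$ such that $X_k=X'_n\in Q'$ and $X[0,k]\subset Q_-$.

For each of the two walks, the expected number of relevant visits to $x\in Q'$ is of order $r^{2-d}$. The expected product of the numbers of visits to $x,x'\in Q'$ is at most $Cr^{2-d}\la x-x'\ra^{2-d}$. Therefore
\[ \E M\ge cr^{4-d},\qquad \E M^2\le Cr^{4-2d}\sum_{x,x'\in Q'}\la x-x'\ra^{4-2d}\le\frac{Cr^{6-d}}{\kappa(r)}. \]

For such a pair, stop the futures $X_{k+\cdot}$ and $X'_{n+\cdot}$ when they leave $Q_+$. Let $i$ and $i'$ be the smallest indices on the path $\gamma=\LE(\eta\oplus X[0,k])$ that they respectively visit. Call the pair \emph{good} if both futures exit through $Q_{\rm end}$ and $i'\le i$.

Given the two pasts, the futures are independent and identically distributed, and each exits through $Q_{\rm end}$ with probability bounded below. By symmetry, the pair is good with conditional probability at least $c$. The number $M'\le M$ of good pairs thus satisfies
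\[ \PP(M'>0)\ge\frac{(\E M')^2}{\E M^2}\ge cr^{2-d}\kappa(r). \]

For a good pair we have $X_\sigma\in Q_{\rm end}$, and $\gamma[0,i]$ is not erased up to time $\sigma$. So $\gamma[0,i]$ is part of $\pi$, and $X'$ visits $U$ at the vertex $\gamma(i')$. On the other hand, the last-exit decomposition gives $\PP(X'\text{ visits }U\mid X)\le Cr^{2-d}\Cp(U)$, because the Green function averaged over the starting point is at most $Cr^{2-d}$ everywhere. Hence
\[ \E\big[\Cp(U);\,X_\sigma\in Q_{\rm end}\big]\ge c\kappa(r). \]
Since $\eta$ avoids $Q_+$, we have $U\subset X[0,\sigma]$. Lemma \ref{cap} gives $\E[\Cp(U)^2]\le C\kappa(r)^2$, and the Paley--Zygmund inequality finishes the proof.
\end{proof}

\subsection{Order of the variance}

\begin{proof}[Proof of Theorem \ref{high}]
Throughout, $r$ ranges over $2,4,8,\dots$

\emph{Upper bound.} Apply \eqref{theta} with $f=g$. The first sum is at most $g(0)\le C$. In the second sum, label each pair so that $v\in\Lambda$ and $g(v)\ge g(v')$. Put
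\[ \rho=\min\{|v-v'|_\infty,\ 1+|v|_\infty,\ \delta(v)\}, \]
with the convention $|v-o|_\infty=\infty$. We claim that
\[ 0\le g(v)-g(v')\le C\rho\,\la v\ra^{1-d}. \]
If $|v-v'|_\infty$ is less than half of each of the other two quantities, this follows from \eqref{grad}. Otherwise we bound the difference by $g(v)$, and use \eqref{green} if $1+|v|_\infty\le\delta(v)$, and \eqref{grad} along a shortest path to the boundary if not.

Next, $\rho^2\le C+C\sum_rr^2\mathbf 1_{\rho\ge10r}$. Taking $f=\mathbf 1_v$ in \eqref{linear} and \eqref{theta} shows that $\sum_{v'}\theta(v,v')\le2d^2$. So the constant term contributes at most $C\sum_v\la v\ra^{2-2d}\le C$.

For a fixed $r\le L$, partition $\Z^d$ into cubes $B(z,r)$. If $v\in B(z,r)$ and $\rho\ge10r$, then $B(z,5r)\subset\Lambda$, $v'\notin B(z,5r)$ and $|z|_\infty\ge8r$. By Lemma \ref{upper}, the scale $r$ contributes at most
\[ Cr^2\cdot r^{d-2}\kappa(r)\sum_{\text{centers } z:\ |z|_\infty\ge8r}|z|^{2-2d}\le Cr^{2-d}\kappa(r). \]
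Summing over $r$ proves the upper bound.

\emph{Lower bound.} For $d\ge5$, \eqref{cycles} gives $\Var h(0)\ge g(0)/12\ge c$. Let $d\in\{3,4\}$ and $r_0\le r\le\varepsilon L$, where $r_0$ is a large constant and $\varepsilon$ a small one. We construct a set $\mathcal A_r$ of excursions in four steps. Let $\mathcal T=[0,16r]\times[-3r,3r]^{d-1}$.
\begin{enumerate}
\item The first visit to $\mathcal T$ occurs at a point $z\in\{0\}\times[-r,r]^{d-1}$. By gambler's ruin and transience, the walk from such a point never returns to $\mathcal T$ with probability at least $c/r$. By time reversal, this event has $\NN$-measure at least $cr^{d-2}$.
\item The event of Lemma \ref{thick} occurs in $z+Q$. It produces a set $U_1$ and an exit point $z'$ with $z'_1=8r$.
\item The event of Lemma \ref{thick} occurs in $z'+Q$. It produces a set $U_2$ and an exit point with first coordinate $16r$.
\item The rest of the excursion avoids $\mathcal T'=[-r,12r]\times[-3r,3r]^{d-1}$.
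\end{enumerate}
In steps 2 and 3, the translate of $Q_+\cup Q_{\rm end}$ lies in a part of $\mathcal T$ not yet visited, so the lemma applies. Steps 2, 3 and 4 each have conditional probability at least $c$. Hence $\NN(\mathcal A_r)\ge cr^{d-2}$.

On $\mathcal A_r$, the sets $U_1$ and $U_2$ belong to a single erased cycle. Indeed, step 3 does not touch the initial segment that contains $U_1$. After step 3, consider the part of the loop-erased path from the first vertex of $U_1$ to the last vertex of $U_2$. It was laid down during steps 2 and 3, and it lies in the initial segment produced by step 3. So it is contained in $\mathcal T'$. None of its vertices is visited again, so it is erased all at once.

We have $|x|\le\sqrt{28}\,r<6r$ on $U_1$ and $|x|\ge8r$ on $U_2$. The intervals
\[ I_r=\big[c_d(7r)^{2-d},\ c_d(6r)^{2-d}\big] \]
are pairwise disjoint. By \eqref{green} and the superharmonicity of $g$, for suitable $r_0$ and $\varepsilon$ we have $g\ge\max I_r$ on $U_1$ and $g\le\min I_r$ on $U_2$.

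For a cycle $K$, let $u^K$ attain the minimum in $\En_K(g)$, and let $u^K_r$ be its truncation to $I_r$. Since the intervals are disjoint,
\[ \En_K(g)\ge\sum_r\En(u_r^K). \]
If $K\supset U_1\cup U_2$, then $u_r^K$ equals $\max I_r$ on $U_1$ and $\min I_r$ on $U_2$. One of these values differs from $u^K_r(o)$ by at least $|I_r|/2$. Regarding $u_r^K-u_r^K(o)$ as a finitely supported function on $\Z^d$, we obtain
\[ \En(u_r^K)\ge\tfrac14|I_r|^2\min\{\Cp(U_1),\Cp(U_2)\}\ge cr^{4-2d}\kappa(r). \]
Finally, \eqref{cycles} and Lemma \ref{erased} give
\[ \Var h(0)\ge\frac1{12}\sum_r\int_{\mathcal A_r}\ \sum_{K\text{ erased from } X}\En(u_r^K)\ \NN(dX)\ge c\sum_{r_0\le r\le\varepsilon L}\frac{\kappa(r)}{r^{d-2}}. \]
The omitted scales contribute $O(1)$ to the sum in the theorem, and that sum diverges for $d=3,4$. This completes the proof.
\end{proof}

\end{document}
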